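# Exact sampling of triangulations, maps and hypermaps of any genus in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that samples an exactly uniform triangulation with $n$ edges of a prescribed closed surface in expected time polynomial in $n$, whatever the genus. The same holds for general maps and for hypermaps, on orientable and non-orientable surfaces. For orientable triangulations the cost is $\tilde O(n^6)$ bit operations. The best bounds we know of from earlier methods are $n^{O(g+1)}$ in genus $g$, and $e^{O(\sqrt n)}$ uniformly in $g$. The algorithm uses exact completion counts, as does the sequential sampler that Clifford and Clifford designed for permutations with a prescribed longest increasing subsequence length.

## 1. Introduction

A *map* is a connected graph embedded in a closed surface so that every face is a disc. Loops and multiple edges are allowed. A map is *rooted* by choosing an edge, a direction along it and a side of it. Rooted maps are considered up to root-preserving homeomorphism. A *triangulation* is a map whose faces all have degree 3. A *hypermap* is a map whose vertices are properly coloured black and white, with the root edge directed from black to white.

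Uniform triangulations with genus proportional to their size are a basic model of random hyperbolic geometry. Their local limit [BL], the order of their diameter [BCL] and their typical distances [Li] are known. We show how to generate them.

**Theorem 1.** There is a randomised algorithm that takes a closed connected surface $\Sigma$, orientable or not, and an integer $n\ge1$. It returns an exactly uniform element of any one of the following sets, or reports that the set is empty:

- **(T)** rooted triangulations of $\Sigma$ with $n$ edges;
- **(Q)** rooted maps on $\Sigma$ with $n$ edges and a prescribed number of vertices;
- **(H)** rooted hypermaps on $\Sigma$ with $n$ edges and prescribed numbers of black and white vertices.

The algorithm uses fair random bits and an expected $n^{O(1)}$ bit operations, with constants independent of $\Sigma$.

**Theorem 2.** For triangulations of orientable surfaces, an expected $\tilde O(n^6)$ bit operations suffice.

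Here $\tilde O$ hides powers of $\log n$. Theorem 1 also holds with the vertex numbers left free, and for unrooted maps (Section 5).

### Previous results

*Fixed genus.* For the sphere, bijections with trees give linear-time samplers for many families [Sc, FPS]. On a fixed surface one can use bijections with labelled one-face maps [CMS, CD].

*Arbitrary genus.* One can apply the recursive method [FZV] to Tutte's edge-deletion equations in higher genus [WL, BC]. A state is then a list of boundary lengths, that is, a partition of an integer at most $2n$ with $O(g+1)$ parts. This gives time
$$\min\{n^{O(g+1)},\ e^{O(\sqrt n)}\},$$
which is the best general bound we know of. Rejection from an unconstrained gluing of triangles does not help in general, since such a gluing typically has only $O(\log n)$ vertices [Ga].

*Related models.* One-face maps of any orientable genus can be sampled through the bijections of [Ch, CFF]. One-face maps also give triangulations weighted by their number of spanning trees [ABB], which is a different law. The sampler of [FLT] for factorisations and the recent mixing bound of [GS] for one-face maps concern fixed genus.

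*Counting.* All three families can be counted in polynomial time, by recurrences derived from integrable hierarchies [GJ, CaC, KZ, BCD]; see [Bo] for recent extensions. These recurrences do not give samplers without a decomposition of the objects. Finding one is an open problem [CaC], solved for one-face maps [CFF] and in genus zero [Lo].

To our knowledge, Theorem 1 gives the first polynomial-time sampler valid in all genera for any of the three families.

### Method

Clifford and Clifford [CC] sample by successive choices weighted by exact completion counts, in the manner of [JVV]. Their counts are sums over superpolynomially many partitions. Their key step is to collapse each sum to one coefficient of a determinant.

We also use exact completion counts, and ours are sums over the partitions in Tutte's equations. Instead of a list of boundary lengths, our recursion carries a weight function on all such lists. The weight functions are combinations of coefficients of a ratio of determinants. In the orientable case it is
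$$
\frac{\det(1-yM)}{\det(1-xM)}=\sum_\mu \frac1{z_\mu}\prod_i (x^{\mu_i}-y^{\mu_i})\operatorname{Tr}M^{\mu_i},
$$
where $z_\mu$ is the order of the centraliser of a permutation of cycle type $\mu$.

These coefficients span a space of polynomial dimension. We show that deleting a *uniformly chosen* boundary edge preserves this space, even when the deletion disconnects the surface. The actual boundary lengths are drawn only as the recursion unwinds.

The differential identity behind this invariance is of a known type, from deformed Calogero–Moser–Sutherland operators and ratios of characteristic polynomials [SV, DL]. We prove the form we need. The new point is that it turns Tutte's decomposition into a polynomial-time sampler.

## 2. Peeling

This section sets up Tutte's classical decomposition in the form we need.

### Gluings

Fix a model T, Q or H and a parameter $b\in\{0,1\}$, and put $\alpha=1+b$. The value $b=0$ gives oriented surfaces and $b=1$ gives all surfaces.

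A *polygon* is an oriented disc whose boundary is divided into sides, one of which is called first. In model T its *size* is its number of sides. In models Q and H its corners are alternately black and white, its first side runs from black to white, and its size is half its number of sides.

A *gluing* of polygons $P_1,\dots,P_r$, with $r\ge1$, is a connected closed surface obtained by adding some *free faces* and identifying all sides in pairs. The rules are as follows.

- Free faces are triangles in T, quadrangles in Q, and have any even degree in H. In Q and H their corners are coloured alternately.
- Free faces are unlabelled and have no first side. They are oriented only if $b=0$.
- Identifications respect colours. If $b=0$, identified sides must have opposite directions.

The *statistic* $\gamma$ of a gluing is the exponent vector of a monomial $\mathbf t^\gamma$. In this monomial $t$ marks edges. In T, $u$ marks vertices. In Q and H, $u$ and $v$ mark black and white vertices. In H, $q$ marks free faces. Write $\delta_0$ for the exponent vector of the monomial $t$.

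For a nonempty partition $\mu=(\mu_1,\dots,\mu_r)$, define a finite set $\mathcal A(\mu;\gamma)$.

- In T and Q, it consists of the gluings with statistic $\gamma$ of polygons of sizes $\mu_1,\dots,\mu_r$.
- In H, an element is a gluing with statistic $\gamma$ of $r$ polygons of any sizes, together with, for each $i$, a composition of the size of $P_i$ into $\mu_i$ positive parts.

In all models we call $\mu_i$ the *index* of $P_i$. If $\gamma$ has $n$ edges, then $\mathcal A(\mu;\gamma)$ is empty unless $|\mu|$ and all entries of $\gamma$ are at most $2n$. Also $|\mathcal A(\mu;\gamma)|\le (2n)^{O(n)}$, since there are $2^{O(n)}$ choices of sizes and compositions and at most $2^n(2n-1)!!$ identifications.

### Operators

Let $\Lambda=\mathbb Q[p_1,p_2,\dots]$, graded by $\deg p_k=k$. Write $p_\mu=\prod_i p_{\mu_i}$ and $\partial_k=\partial/\partial p_k$, and set $p_k=0$ for $k\le0$. Define linear functionals by
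$$F_\gamma(p_\mu)=|\mathcal A(\mu;\gamma)|,\qquad F_\gamma(1)=0,\qquad F=\sum_\gamma \mathbf t^\gamma F_\gamma .$$
Let $\Delta:\Lambda\to\Lambda\otimes\Lambda$ be the algebra homomorphism with $\Delta p_k=p_k\otimes1+1\otimes p_k$. For integers $m\le1$ and $h\ge-1$, put
$$
\begin{aligned}
L_m&=\sum_{k\ge1}k\,p_{k+m}\partial_k,\\
D_h&=\alpha\sum_{i,j\ge1}ij\,p_{i+j-h}\partial_i\partial_j
+b\sum_{k\ge1}k(k-1)p_{k-h}\partial_k
+\sum_{i,j\ge1}(i+j+h)p_ip_j\partial_{i+j+h},\\
B_hf&=\sum_{i,j\ge1}(i+j+h)\,(p_i\otimes p_j)\,\Delta(\partial_{i+j+h}f).
\end{aligned}
$$
Each model has operators $A,B$ and a functional $C$, which vanishes on all monomials not listed.

| Model | $A$ | $B$ | $C$ |
|---|---|---|---|
| T | $L_1+D_2+2uL_{-2}$ | $B_2$ | $C(p_2)=2u(u+b)$, $C(p_1^2)=2\alpha u$ |
| Q | $L_1+D_1+(u+v)L_{-1}$ | $B_1$ | $C(p_1)=uv$ |
| H | $(q+b)(L_0+L_1)+D_1+2D_0+D_{-1}+(u+v)(L_{-1}+L_0)$ | $B_1+2B_0+B_{-1}$ | $C(p_1)=uv$ |

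Write $tA=\sum_\delta\mathbf t^\delta A_\delta$ and $tC=\sum_\gamma\mathbf t^\gamma C_\gamma$.

**Lemma 3.** Each nonempty partition $\mu$ has a finite set of *moves*. Each move has an *outcome*, which is either terminal (a statistic $\gamma$), unary (a pair $(\delta,\nu)$), or binary (an ordered pair $(\nu,\nu')$). Here $\nu,\nu'$ are nonempty partitions. The following hold.

1. The set $\{1,\dots,|\mu|\}\times\mathcal A(\mu;\gamma)$ is in bijection with the disjoint union of:
   - the terminal moves of $\mu$ with outcome $\gamma$;
   - the unary moves of $\mu$, each together with an element of $\mathcal A(\nu;\gamma-\delta)$;
   - the binary moves of $\mu$, each together with an element of $\mathcal A(\nu;\gamma')\times\mathcal A(\nu';\gamma'')$ for some $\gamma'+\gamma''=\gamma-\delta_0$.

   The inverse bijection is computable in polynomial time.
2. The numbers of moves of $\mu$ with a given outcome are, respectively,
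$$C_\gamma(p_\mu),\qquad [p_\nu]A_\delta p_\mu,\qquad [p_\nu\otimes p_{\nu'}]Bp_\mu.$$
3. Given an outcome and $\ell\le2n$, only $O(n^2)$ partitions $\mu$ of $\ell$ have a move with that outcome. In polynomial time one can list them, count these moves for each $\mu$, and draw one such move uniformly.

*Proof.* Assign $\mu_i$ of the labels $1,\dots,|\mu|$ to $P_i$. A label selects a polygon $P$, of size $k$ say. Carry out the identification involving the first side of $P$, and erase the resulting edge. Put $h=2$ in T and $h=1$ in Q and H. There are four cases.

- *Absorb.* The partner side belongs to a free face. The union is a polygon of size $k+1$ in T and Q. In H it has size $k+e$, where the free face has size $e+1\ge1$. There is one possibility for each size of free face, because free faces carry no marking.
- *Join.* The partner belongs to another polygon, of size $j$. There are $\alpha j$ possibilities, and the union is a polygon of size $k+j-h$.
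- *Twist.* The partner belongs to $P$ and is identified in the same direction. There are $b(k-1)$ possibilities. Then $P$ becomes a Möbius band, which we replace by a polygon of size $k-h$ with the same boundary.
- *Cut.* The partner belongs to $P$ and is identified in the opposite direction. There is one possibility for each pair $i,j\ge0$ with $i+j=k-h$. Then $P$ becomes an annulus, which we replace by polygons of sizes $i$ and $j$.

A polygon of size zero stands for a completed vertex, which we record and delete. In Q and H this happens only in a cut, and the vertex is white if $i=0$ and black if $j=0$. All other vertices are preserved.

If no new polygon has positive size, then by connectedness the erased edge was the only edge. These are the terminal moves. In T they are the cut or twist of a single polygon of size 2, and the join of two polygons of size 1. In Q and H the only one is the cut of a single polygon of size 1. This gives $C$.

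Otherwise the new surface is connected, except possibly after a cut with $i,j\ge1$. Such a cut may leave two components, one containing each new polygon. This is the binary case.

*Models T and Q.* A move consists of the label, the possibility chosen above and, in the binary case, the distribution of the other polygons between the components. The order, first sides and orientations of the resulting polygons are fixed by a convention depending only on $\mu$ and the move. For $b=0$ the orientations are inherited.

Given a move and any gluing or gluings of its outcome, we restore the disc, band or annulus and redraw the edge. This is the inverse construction, which proves (1).

A polygon of index $k$ has $k$ labels. Hence absorptions give $L_1$. Joins, twists and nonseparating cuts with $i,j\ge1$ give the three sums in $D_h$. Cuts that complete exactly one vertex give $2uL_{-2}$ or $(u+v)L_{-1}$. Separating cuts give $B_h$, with $\Delta$ distributing the other polygons. This proves (2).

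*Model H.* We must also update the compositions. Now let $k$ be the index of $P$, and let $(\lambda_1,\dots,\lambda_k)$ be its composition. A *position* in it is a triple $(a,\sigma,\sigma')$ with $1\le a\le k$, $\sigma,\sigma'\ge0$ and $\sigma+\sigma'=\lambda_a-1$. The number of positions is the size of $P$, so positions can index the possibilities above. We use the following rules and then delete zero parts.

- *Absorb.* Append $e$. The index becomes $k$ or $k+1$.
- *Join* with a polygon of index $j$. The possibilities are its positions, each taken $\alpha$ times. Replace its $a$-th part by $\sigma,\sigma'$ and append the result to $\lambda$. For each of the $j$ values of $a$, the four patterns of vanishing of $(\sigma,\sigma')$ give indices $k+j-1$, $k+j$, $k+j$ and $k+j+1$.
- *Twist.* The possibilities are the positions of $P$ with $(a,\sigma)\ne(1,0)$. Replace $\lambda_a$ by $\sigma,\sigma'$. The indices $k-1$, $k$ and $k+1$ arise from $k-1$, $2k-1$ and $k$ choices of $a$ and pattern, respectively.
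- *Cut.* The new compositions are $(\lambda_1,\dots,\lambda_{a-1},\sigma)$ and $(\sigma',\lambda_{a+1},\dots,\lambda_k)$. A pair of positive indices arises once if its sum is $k\pm1$, and twice if its sum is $k$. If one composition is empty, the other has index $k-1$ or $k$.

A move now records $a$ and which of $e,\sigma,\sigma'$ vanish, but not their values. Those values, and the old compositions, are recovered uniquely from the move and arbitrary new compositions of the stated indices. So (1) holds.

Absorptions give $q(L_0+L_1)$, and cuts that complete one vertex give $(u+v)(L_{-1}+L_0)$. Joins and the remaining cuts give the corresponding parts of $D_1+2D_0+D_{-1}$ and $B_1+2B_0+B_{-1}$. Twists give the twist part of $D_1+2D_0+D_{-1}$ plus $b(L_0+L_1)$, because
$$(k-1,\,2k-1,\,k)=(k-1)(1,2,1)+(0,1,1).$$
This proves (2).

*Part (3).* Terminal outcomes are immediate. Otherwise $\mu$ is obtained from $\nu$, or from $\nu\cup\nu'$, by changing one part, splitting one part or merging two parts. Since $|\mu|=\ell$ is given, there are $O(n^2)$ candidates.

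Each candidate has $O(n^2)$ moves, apart from the distribution of the other polygons in a binary move. The number of distributions with the required outcome is a product of binomial coefficients. A uniform one is obtained by choosing a uniform subset of the required cardinality among the polygons of each index. ∎

Taking cardinalities and using linearity, every homogeneous $f\in\Lambda$ of degree $\ell\ge1$ satisfies
$$
\ell F_\gamma(f)=C_\gamma(f)+\sum_\delta F_{\gamma-\delta}(A_\delta f)+\sum_{\gamma'+\gamma''=\gamma-\delta_0}(F_{\gamma'}\otimes F_{\gamma''})(Bf).\tag{1}
$$

## 3. A small invariant space

Take variables $x_1,\dots,x_{2+b}$ and constants
$$(\varepsilon_a)=(1,-1)\ \text{ if } b=0,\qquad (\varepsilon_a)=(\tfrac12,\tfrac12,-1)\ \text{ if } b=1.$$
They satisfy
$$\sum_a\varepsilon_a=0,\qquad \alpha\varepsilon_a^2+b\varepsilon_a=1.\tag{2}$$
Put $w_k=\sum_a\varepsilon_ax_a^k$, so that $w_0=0$, and define
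$$
\Phi=\exp\Big(\sum_{k\ge1}\frac{w_kp_k}{k}\Big)=\sum_\mu\frac{w_{\mu_1}w_{\mu_2}\cdots}{z_\mu}\,p_\mu.\tag{3}
$$
Under the substitution $p_k=\operatorname{Tr}M^k$, this is $\prod_a\det(1-x_aM)^{-\varepsilon_a}$.

Let $e_\kappa=[x^\kappa]\Phi$, a homogeneous element of $\Lambda$ of degree $|\kappa|$. For $\ell\ge1$ put
$$V_\ell=\operatorname{span}\{e_\kappa:|\kappa|=\ell\},\qquad V=\bigoplus_{\ell\ge1}V_\ell.$$
The spanning family of $V_\ell$ has at most $(\ell+1)^2$ members. We store elements of $V_\ell$ by coordinates in this family. The coordinates need not be unique.

**Lemma 4.** Let $\theta_a=x_a\,\partial/\partial x_a$. For $m\le1$ and $h\ge-1$,
$$L_m\Phi=\sum_ax_a^{-m}\theta_a\Phi,\qquad B_h\Phi=\sum_a\varepsilon_a^{-1}x_a^h\,\theta_a\Phi\otimes\theta_a\Phi,$$
$$
D_h\Phi=\sum_ax_a^h\Big(\varepsilon_a^{-1}\theta_a+\alpha(h+1)\varepsilon_a+b(h-1)+2\alpha\sum_{c\ne a}\frac{\varepsilon_cx_a}{x_a-x_c}\Big)\theta_a\Phi.
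$$

*Proof.* Put $R_a=\sum_{k\ge1}x_a^kp_k$. From the definition of $\Phi$,
$$k\partial_k\Phi=w_k\Phi,\qquad \Delta\Phi=\Phi\otimes\Phi,$$
$$\theta_a\Phi=\varepsilon_aR_a\Phi,\qquad \varepsilon_a^{-1}\theta_a^2\Phi=(\varepsilon_aR_a^2+\theta_aR_a)\Phi.\tag{4}$$

We have $L_m\Phi=\sum_{k\ge1}w_{k-m}p_k\Phi$. When $m=1$, the term $k=1$ may be included because $w_0=0$. This gives the first identity. The second follows from
$$\sum_{i,j\ge1}w_{i+j+h}\,p_i\otimes p_j=\sum_a\varepsilon_ax_a^hR_a\otimes R_a.$$

For the third, apply each of the three sums in $D_h$ to $\Phi$ and divide by $\Phi$. Terms containing $w_0$ may again be added freely. Summing geometric progressions, the first sum gives
$$
\alpha\sum_{k\ge1}p_k\sum_{i=0}^{k+h}w_iw_{k+h-i}
=\alpha\sum_a\varepsilon_a^2x_a^h(\theta_a+h+1)R_a+2\alpha\sum_a\sum_{c\ne a}\frac{\varepsilon_a\varepsilon_cx_a^{h+1}}{x_a-x_c}R_a.
$$
The second gives
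$$b\sum_{k\ge1}(k+h-1)w_{k+h}p_k=b\sum_a\varepsilon_ax_a^h(\theta_a+h-1)R_a.$$
The third gives $\sum_a\varepsilon_ax_a^hR_a^2$.

In the total, the coefficient of $x_a^h\theta_aR_a$ is $\alpha\varepsilon_a^2+b\varepsilon_a$, which equals 1 by (2). Now apply (4). ∎

**Lemma 5.** In each model the following hold.

1. $A_\delta V\subseteq V$ and $BV\subseteq V\otimes V$. For $1\le|\kappa|\le2n$, one can compute in polynomial time integer coordinates for $A_\delta e_\kappa$ and $Be_\kappa$, of absolute value $O(n^2)$.
2. $p_\ell=\varepsilon_1^{-1}\sum_{|\kappa|=\ell}\kappa_1e_\kappa$, so $p_\ell\in V_\ell$.
3. Let $1\le|\kappa|\le2n$, and let $\gamma$ have at most $n$ edges. Then $[p_\mu]e_\kappa$, for any given $\mu$, and $F_\gamma(e_\kappa)$ are computable in polynomial time. Both are integer multiples of $1/K$, where $K=2^{2n}(2n)!$, and have absolute value $(2n)^{O(n)}$.

*Proof.* (1) In each degree in the $p_k$, Lemma 4 is an identity of rational functions of $x$. Expand every $x_a/(x_a-x_c)$ as a geometric series in the region $|x_1|>|x_2|>\cdots>0$, and take the coefficient of $x^\kappa$. By homogeneity, only polynomially many $e_{\kappa'}$ occur on the right. The constant $e_0=1$ does not occur, since $\theta_a$ kills it. The numbers $\varepsilon_a^{-1}$ and $\alpha\varepsilon_a$ are integers, and each $\theta_a$ contributes a factor $O(n)$.

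(2) Set all $x_a=1$ in $\theta_1\Phi=\varepsilon_1R_1\Phi$. Then every $w_k$ vanishes, so $\Phi=1$. Take the part of degree $\ell$.

(3) By (3), $[p_\mu]e_\kappa=z_\mu^{-1}[x^\kappa]\prod_iw_{\mu_i}$. This is a coefficient in a product of polynomials in at most three variables. The claims on denominators and magnitudes follow because $z_\mu$ divides $|\mu|!$, the polynomial $2w_k$ has bounded integer coefficients, and $|\mathcal A(\mu;\gamma)|\le(2n)^{O(n)}$.

Finally, apply equation (1) to $f=e_\kappa$. By part (1), it expresses $F_\gamma(e_\kappa)$ through values of the same kind with fewer edges. There are polynomially many such values, and those with $|\kappa|>2n$ vanish. Tabulate them in order of the number of edges. ∎

## 4. The sampler

Call $f=\sum_\mu f_\mu p_\mu$ *nonnegative* if every $f_\mu\ge0$, and define this likewise in $\Lambda\otimes\Lambda$. The coordinates of a nonnegative $f$ in the family $e_\kappa$ may have either sign. By Lemma 3(2), the operators $A_\delta$ and $B$ preserve nonnegativity.

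The following procedure takes a nonnegative $f\in V_\ell$ with $F_\gamma(f)>0$. It returns a partition $\mu$ and an element $M\in\mathcal A(\mu;\gamma)$.

**Sample$(f,\gamma)$**

1. Split each $A_\delta f$ into homogeneous components, and $Bf$ into bihomogeneous components. Equation (1) then writes $\ell F_\gamma(f)$ as a sum of nonnegative terms. Choose a term with probability proportional to its value.

2. Obtain an outcome, and gluings for it, as follows.
   - If the term is $C_\gamma(f)$, the outcome is the terminal outcome $\gamma$.
   - If the term is $F_{\gamma-\delta}(G)$, draw $(\nu,M')=\mathrm{Sample}(G,\gamma-\delta)$. The outcome is $(\delta,\nu)$.
   - If the term is $(F_{\gamma'}\otimes F_{\gamma''})(G)$, compute in this order
$$
\begin{aligned}
G'&=(\mathrm{id}\otimes F_{\gamma''})G,&\quad(\nu,M')&=\mathrm{Sample}(G',\gamma'),\\
G''&=([p_\nu]\otimes\mathrm{id})G,&\quad(\nu',M'')&=\mathrm{Sample}(G'',\gamma'').
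\end{aligned}
$$
     The outcome is $(\nu,\nu')$.

3. Among all pairs consisting of a partition $\mu$ of $\ell$ and a move of $\mu$ with this outcome, choose one with probability proportional to $f_\mu$. Apply the inverse bijection of Lemma 3, discard the label, and return $(\mu,M)$.

**Proposition 6.** The procedure returns each pair $(\mu,M)$ with $M\in\mathcal A(\mu;\gamma)$ with probability $f_\mu/F_\gamma(f)$. If $f=p_\ell$ and $\gamma$ has $n$ edges, it runs in expected time $n^{O(1)}$.

*Proof.* **The recursive calls are valid.** By Lemma 5(1), $G$ lies in $V$ or in $V\otimes V$. Applying any linear functional to one factor of $V\otimes V$ gives an element of $V$, so $G',G''\in V$. All arguments of recursive calls are homogeneous and nonnegative.

Let $Z>0$ be the value of the chosen term. In the unary case $F_{\gamma-\delta}(G)=Z$. In the binary case $F_{\gamma'}(G')=Z$ and $F_{\gamma''}(G'')=[p_\nu]G'$. The latter is positive because $\nu$ was returned by the first call.

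**The output law.** We use induction on the number of edges. For an outcome $o$, put
$$\omega(o)=\sum_\mu f_\mu\cdot\#\{\text{moves of }\mu\text{ with outcome }o\}.$$
By Lemma 3(2), this equals $C_\gamma(f)$, $[p_\nu]G$ or $[p_\nu\otimes p_{\nu'}]G$ in the three cases. We claim that steps 1 and 2 produce a given outcome $o$, with given gluings, with probability
$$\frac{\omega(o)}{\ell F_\gamma(f)}.\tag{5}$$
The terminal case is immediate. By induction, the probabilities in the unary and binary cases are
$$
\frac{Z}{\ell F_\gamma(f)}\cdot\frac{[p_\nu]G}{Z}
\qquad\text{and}\qquad
\frac{Z}{\ell F_\gamma(f)}\cdot\frac{[p_\nu]G'}{Z}\cdot\frac{[p_\nu\otimes p_{\nu'}]G}{[p_\nu]G'}.
$$
This proves (5).

Step 3 selects a given move of $\mu$ with probability $f_\mu/\omega(o)$. By Lemma 3(1), each triple consisting of $\mu$, a label and $M$ therefore has probability $f_\mu/(\ell F_\gamma(f))$. Summing over the $\ell$ labels gives the stated law.

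**The running time.** Each call accounts for one edge, so there are exactly $n$ calls. In every call the degree is at most $2n$, because $F_\gamma(f)>0$.

The initial coordinates are given by Lemma 5(2). To pass to a recursive call we apply one of the integer matrices of Lemma 5(1), and then at most one of the functionals of Lemma 5(3). This multiplies a common denominator of the coordinates by at most $K$, and their maximum absolute value by at most $(2n)^{O(n)}$. The recursion has depth at most $n$, so all coordinates have $\tilde O(n^2)$ bits.

Step 1 has polynomially many terms, which are evaluated from the table of Lemma 5(3). Step 3 needs $f_\mu$ only for the $O(n^2)$ partitions in Lemma 3(3), and Lemma 5(3) supplies these values. At no point is $f$ expanded in all the $p_\mu$.

Each weighted choice is made exactly: clear denominators, and draw a uniform integer by rejection from the next power of two. This takes fewer than two trials on average. ∎

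## 5. Proof of Theorem 1

By Proposition 6, $\mathrm{Sample}(p_\ell,\gamma)$ is uniform on $\mathcal A((\ell);\gamma)$. Regard the single polygon as the root face and its first side as the root.

- In model T with $\ell=3$, the gluings are rooted triangulations.
- In model Q with $\ell=2$, they are rooted bipartite quadrangulations. Tutte's bijection draws in each quadrangle the diagonal between its black corners, then deletes the white vertices and the original edges. On every surface it matches rooted bipartite quadrangulations with $2n$ edges and $k$ black vertices with rooted maps with $n$ edges and $k$ vertices (see [CD]).
- In model H with $\ell=1$, the composition has one part and carries no information. The gluings are rooted hypermaps.

In each case Euler's formula determines $\gamma$ from $\chi(\Sigma)$ and the prescribed parameters. Conversely, $\gamma$ determines the Euler characteristic. If $\Sigma$ is orientable, we take $b=0$ and are done.

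If $\Sigma$ is non-orientable, we take $b=1$ and repeat until the output is non-orientable, which can be tested by a traversal of the faces. It remains to bound the number of trials. Write $\mathcal A^0$ and $\mathcal A^1$ for the sets with $b=0$ and $b=1$. The pair $(\mu,\gamma)$ determines the number of faces, so all elements of a nonempty $\mathcal A^0(\mu;\gamma)$ have the same genus $g$.

**Lemma 7.** If $\mu$ has $r$ parts and $\mathcal A^0(\mu;\gamma)$ is nonempty, then
$$|\mathcal A^1(\mu;\gamma)|\ge2^{g+r-1}|\mathcal A^0(\mu;\gamma)|.$$

*Proof.* We compare the two decompositions of Lemma 3, by induction on the number of edges. Every move for $b=0$ is also a move for $b=1$, with the same outcome. For $b=1$ there are twice as many joins with each outcome.

For $b=0$, the quantity $g+r-1$ behaves as follows.

- A nonterminal join decreases it by one.
- An absorption, or a cut that completes one vertex, changes neither $g$ nor $r$.
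- A nonseparating cut into two polygons decreases $g$ by one and increases $r$ by one.
- For a separating cut, $g'+g''=g$ and $r'+r''=r+1$, so the quantity is the sum of its values on the two components.
- It equals 0 before a terminal cut and 1 before a terminal join.

Thus each term of the decomposition for $b=0$ is matched by terms for $b=1$ whose total is at least $2^{g+r-1}$ times as large. ∎

When $r=1$, the orientable elements of $\mathcal A^1$ correspond bijectively to $\mathcal A^0$, by extending the orientation of the polygon. Since $\chi(\Sigma)\le1$, any such element has genus at least 1. By Lemma 7 they make up at most half of $\mathcal A^1$, so at most two trials are needed on average.

The size of the target set is $|\mathcal A^0|$ or $|\mathcal A^1|-|\mathcal A^0|$. Lemma 5 computes it, which also detects emptiness. This proves Theorem 1. ∎

**Variants.** To leave the vertex numbers free, first draw them in proportion to these counts. To obtain a uniform unrooted map, compute the number $\rho\le4n$ of inequivalent rootings of the output, by comparing canonical traversals from each root. Accept with probability $1/\rho$. This takes at most $4n$ trials on average.

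## 6. Proof of Theorem 2

For orientable triangulations, a change of variables removes all signs. Take model T with $b=0$, and put
$$x_1=x=s+d,\qquad x_2=y=s-d,\qquad E_{i,j}=[s^id^j]\Phi.$$
Then
$$w_k=2\sum_{j\text{ odd}}\binom kj s^{k-j}d^j.$$
Hence every $E_{i,j}$ is nonnegative, $E_{i,0}=0$ for $i\ge1$, and $E_{2,1}=2p_3$.

Let subscripts on $\Phi$ denote derivatives. Lemma 4 gives
$$D_2\Phi=x^4\Phi_{xx}-y^4\Phi_{yy}+2x^3\Phi_x-2y^3\Phi_y-\frac{2xy}{x-y}(x^2\Phi_x+y^2\Phi_y).$$
Substitute $\partial_x=\frac12(\partial_s+\partial_d)$ and $\partial_y=\frac12(\partial_s-\partial_d)$, and put
$$U=2sd(s^2+d^2),\qquad W=s^4+6s^2d^2+d^4.$$
The identities of Lemma 4 become
$$
\begin{aligned}
L_1\Phi&=\Phi_s,\\
L_{-2}\Phi&=(s^3+3sd^2)\Phi_s+(3s^2d+d^3)\Phi_d,\\
D_2\Phi&=U(\Phi_{ss}+\Phi_{dd})+W\Phi_{sd}-\frac{s^4}{d}\Phi_s+(6s^2d+3d^3)\Phi_s+8sd^2\Phi_d,\\
B_2\Phi&=U(\Phi_s\otimes\Phi_s+\Phi_d\otimes\Phi_d)+\tfrac12W(\Phi_s\otimes\Phi_d+\Phi_d\otimes\Phi_s).
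\end{aligned}
$$
The only negative term is absorbed by the term $s^4\Phi_{sd}$ of $W\Phi_{sd}$, since
$$s^4\Big(\Phi_{sd}-\frac{\Phi_s}{d}\Big)=\sum_{i,j\ge1}i(j-1)E_{i,j}\,s^{i+3}d^{j-1}.$$
Therefore $A_\delta E_{i,j}$ is a nonnegative combination of $O(1)$ elements $E_{i',j'}$. Likewise $BE_{i,j}$ is a nonnegative combination of $O(n^2)$ tensors $E_{i',j'}\otimes E_{i'',j''}$.

By (1), the series $S=F(\Phi)$ satisfies
$$
\begin{aligned}
\frac{sS_s+dS_d}{t}={}&4u^2sd+4ud^2+U\,(S_{ss}+S_{dd}+S_s^2+S_d^2)+W\,(S_{sd}+S_sS_d)-\frac{s^4}{d}S_s\\
&+(1+6s^2d+3d^3+2us^3+6usd^2)\,S_s+(8sd^2+6us^2d+2ud^3)\,S_d.
\end{aligned}\tag{6}
$$
On coefficients, this is a recurrence without subtraction. As a check, it gives
$$\tfrac12[s^2d]S=(4u^3+u)\,t^3+(32u^4+28u^2)\,t^6+\cdots.$$
These are the known numbers of rooted triangulations of the sphere and the torus with two and four faces [GJ].

**Preprocessing.** For $k\le n$, the coefficient $[t^k]S$ is a polynomial of degree $O(n)$ in each of $s,d,u$. After multiplication by $K$, its coefficients are integers of $\tilde O(n)$ bits. Computing all these polynomials from (6) takes $O(n^2)$ polynomial products. Each costs $\tilde O(n^4)$ bit operations, by Kronecker substitution and fast integer multiplication. The total is $\tilde O(n^6)$.

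**Sampling.** Start from $f=E_{2,1}$. In step 1, split $A_\delta f$ and $Bf$ into the individual nonnegative summands just described. Up to an irrelevant scalar, every recursive call then has a single $E_{i,j}$ as its argument. Summing over the summands shows that (5) still holds, so the output law is unchanged.

In each call, step 1 has $O(n^4)$ terms, counting the choices of $\gamma'$. Each term is a product of numbers of $\tilde O(n)$ bits.

Step 3 has $O(n^2)$ candidates $\mu$. For each, $[p_\mu]E_{i,j}$ is computed in $\tilde O(n^3)$ bit operations by multiplying univariate polynomials. Its moves are counted within the same bound, by the enumeration in Lemma 3(3). Reversing the chosen move costs $\tilde O(n)$.

Thus each of the $n$ calls costs an expected $\tilde O(n^5)$ bit operations. This proves Theorem 2. ∎

## 7. What remains open

The first identity of Lemma 4 fails for $m\ge2$, so the method does not cover arbitrary prescribed face degrees. We also do not treat triangulations in which loops or multiple edges are forbidden. Finally, equation (6) has two auxiliary variables, and it does not give a bijective proof of the Goulden–Jackson recurrence.
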